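\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Tensor algebras in loop space homology]
{Tensor algebras in the loop space homology of simply-connected finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rational loop space homology of a simply-connected finite complex
either grows polynomially or contains a free associative algebra on two generators,
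over which it is a free module. This proves the associative form of the
Avramov--F\'elix conjecture. The same alternative holds mod~$p$ when $p$ exceeds the
dimension, and for the Ext algebra of a local ring whose residue characteristic is
not~$2$. All three statements follow from a general theorem on graded Lie algebras of
finite depth.
\end{abstract}

\maketitle

\section{Introduction}

The homology of the based loop space $\Omega X$ is one of the richest invariants of a
simply-connected space $X$. It is a ring under loop multiplication, rationally it
determines the ranks of the homotopy groups, and for a manifold it gives lower bounds
on the number of geodesics joining two points. The basic non-commutative example is a
wedge of two spheres, whose loop space homology is a tensor algebra on two generators.

Beben and Theriault~\cite{BT} found this example inside many manifolds. Let $M$ be a
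simply-connected four-manifold whose second Betti number is at least three, or a
connected sum of two or more products of two simply-connected spheres. They express
$\Omega M$ as a product in which one factor, included by a loop map, is the loops on a
wedge of at least two spheres. They treat highly connected manifolds in the same way.
Thus $H_*(\Omega M)$ contains a tensor algebra on two generators and is a free module
over it. Results of this kind continue to be developed, see for instance~\cite{BCHST},
but each depends on finding a suitable fibration or cell attachment.

Rational homotopy theory predicts that no special structure should be needed. Let $X$ be
a simply-connected finite complex and let $L_X=\pi_*(\Omega X)\otimes\Q$, so that
$H_*(\Omega X;\Q)$ is the enveloping algebra $UL_X$~\cite{MM}. Either $L_X$ is finite
dimensional, and $X$ is \emph{elliptic}, or $L_X$ grows exponentially, and $X$ is
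\emph{hyperbolic}~\cite{FHT1}. The Avramov--F\'elix conjecture, which dates from the
early 1980s, asserts that in the second case $L_X$ contains a free Lie algebra on two
generators; see~\cite{Av1} and~\cite[Section~39]{RHT}. Free Lie subalgebras have been
produced for various local rings~\cite{Av1}, for spaces of category two~\cite{FT}, for
Lie algebras of depth one~\cite{BJ}, and from inert cells~\cite{HL}. For a general
hyperbolic $X$ it is known that the solvable ideals of $L_X$ are finite
dimensional~\cite{FHJLT}, that there are few Engel elements~\cite{FHT2}, and that the
exponential growth is very regular~\cite{FHT3}. But growth alone cannot produce free
subalgebras, as Golod's nil algebras show~\cite{Go}.

The conjecture has an associative form, which asks for a tensor algebra on two generators
in the Pontryagin ring. In this paper we prove it. We know of no earlier proof for general
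finite complexes, or for general closed manifolds. Write $T(a,b)$ for the free associative
algebra on $a$ and $b$.

\begin{theorem}\label{main}
Let $X$ be a simply-connected $CW$-complex of finite type and finite
Lusternik--Schnirelmann category. Let $\K=\Q$, or let $X$ be finite and $\K=\mathbb{F}_p$
with $p>\dim X$. Then exactly one of the following holds:
\begin{enumerate}
\item[(a)] $H_*(\Omega X;\K)$ has polynomial growth;
\item[(b)] there are classes $a,b\in H_*(\Omega X;\K)$, of the same positive even degree,
which generate a free associative algebra, and $H_*(\Omega X;\K)$ is a free right
$T(a,b)$-module.
\end{enumerate}
If $\K=\Q$ then {\rm (b)} holds if and only if $L_X$ is infinite dimensional.
\end{theorem}

So every hyperbolic finite complex behaves, in rational homology, as though the loops on
a wedge of two spheres split off its loop space.

\begin{corollary}\label{cor}
Let $X$ be a hyperbolic simply-connected finite complex. Then the following hold:
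\begin{enumerate}
\item[(a)] $H_*(\Omega X;\Z)$ contains a free ring on two homogeneous generators;
\item[(b)] there is a $d>0$ such that
$\dim H_{n+d}(\Omega X;\Q)\geq 2\dim H_n(\Omega X;\Q)$ for every~$n$;
\item[(c)] if $g\colon X\to Y$ is a map to a simply-connected space and
$\pi_*(g)\otimes\Q$ has infinite dimensional kernel, then the classes in
Theorem~\ref{main}\,{\rm (b)} can be chosen in the kernel of $H_*(\Omega g;\Q)$.
\end{enumerate}
\end{corollary}

The full Avramov--F\'elix conjecture says that $a$ and $b$ can be chosen to be primitive.
We do not prove this. Nor does Theorem~\ref{main} cover the primes $p\leq\dim X$, where
loop space homology need not be an enveloping algebra.

Theorem~\ref{main} is a case of a purely algebraic result. Throughout, $\K$ is a field of
characteristic other than $2$. A \emph{graded Lie algebra} $L$ is concentrated in positive
degrees and finite dimensional in each degree, and in characteristic $3$ it satisfies
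$[x,[x,x]]=0$ for $x$ of odd degree. Its even and odd parts are $L_\ev$ and $L_\odd$.
The \emph{depth} of $L$ is the least $i$ with $\Ext^i_{UL}(\K,UL)\neq 0$, and is infinite
if there is no such~$i$.

\begin{theorem}\label{lie}
Let $L$ be an infinite dimensional graded Lie algebra of finite depth. Then there are
elements $a,b\in U(L_\ev)$, of the same positive degree, for which the map
\[ UL\oplus UL\longrightarrow UL,\qquad (u,v)\longmapsto ua+vb \]
is injective. These elements generate a free associative algebra, and $UL$ is a free right
$T(a,b)$-module.
\end{theorem}

This applies equally well in commutative algebra, where the conjecture has one of its
sources.

\begin{theorem}\label{local}
Let $R$ be a commutative Noetherian local ring whose residue field $\K$ does not have
characteristic~$2$. If $R$ is not a complete intersection, then $\Ext_R^*(\K,\K)$ contains
a free associative algebra on two homogeneous generators and is a free module over it.
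\end{theorem}

The proof of Theorem~\ref{lie} starts from an observation of Jategaonkar~\cite{Ja}: a domain
with no free subalgebra satisfies the Ore condition. Suppose that $L$ is even and that $UL$
is Ore. Then a resolution of $\K$ becomes contractible when we invert the elements coming
from the part of $L$ above any given degree. A finite piece of the contraction uses only
finitely many denominators. Repeating this at higher and higher degrees gives denominators
whose symbols are polynomials in disjoint sets of variables. They form a regular sequence
as long as we please, and a \v Cech complex of microlocalizations shows that the depth is
infinite. This is carried out in Section~\ref{sec:vanish}. The first step is modelled on
the vanishing of $\ell^2$-homology for amenable groups~\cite{CG}. Elements of odd degree
create zero divisors, and Section~\ref{sec:depth} deals with them by a comparison of
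Hilbert series.

\section{A general vanishing theorem}\label{sec:vanish}

All subalgebras and modules are graded, and $V^\vee$ is the graded dual of $V$. In this
section $\g$ is a graded Lie algebra concentrated in even degrees, and $U=U\g$. Let
$\g_{\geq n}$ be the ideal spanned by the elements of degree at least $n$, and let
$\Sigma_n$ be the set of nonzero homogeneous elements of $U\g_{\geq n}$. Left multiplication
on $U$ makes $U^\vee$ a right $U$-module.

\begin{definition}
The algebra $U$ is \emph{Ore} if $Ua\cap Ub\neq 0$ for all nonzero homogeneous $a,b\in U$.
A left $U$-module $M$ is \emph{deeply torsion} if, for every $n$, each homogeneous element
of $M$ is annihilated by some element of $\Sigma_n$.
\end{definition}

For example, the trivial module is deeply torsion when $\g$ is infinite dimensional. Our
goal is Theorem~\ref{vanish}, which says that if $U$ is Ore and $M$ is deeply torsion then
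$\Tor^U_*(U^\vee,M)=0$. We first record some standard facts.

\medskip
\noindent\textbf{Observations}:
\begin{enumerate}
\item Filter $U$ by word length, $F_0U\subset F_1U\subset\cdots$. By the
Poincar\'e--Birkhoff--Witt (PBW) Theorem, the associated graded algebra $S$ is a polynomial
ring whose variables are a homogeneous basis of $\g$. In particular $U$ is a domain. The
\emph{symbol} $\sigma(u)\in S$ of a nonzero $u\in U$ is its leading term. If $u\in\Sigma_n$
then $\sigma(u)$ involves only variables of degree at least~$n$. The word ``degree'' always
refers to the grading of $\g$, never to word length.

\item If $\mathfrak{h}\subset\g$ is a subalgebra then $U$ is a free right
$U\mathfrak{h}$-module. So if $a,b\in U\mathfrak{h}$ and the map $(u,v)\mapsto ua+vb$ is
injective on $U\mathfrak{h}\oplus U\mathfrak{h}$, then it is injective on $U\oplus U$.
Hence if $U$ is Ore, so is $U\mathfrak{h}$.

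\item If $F$ is a bounded complex of finitely generated free left $U$-modules, then
$\Hom_U(F,U)$ and $U^\vee\otimes_UF$ are finite dimensional in each degree and are dual to
each other.
\end{enumerate}

\begin{lemma}\label{ore}
If $U$ is Ore then $\Sigma_n$ is a left Ore set in $U$. That is, for all $u\in U$ and
$s\in\Sigma_n$ there is an $s'\in\Sigma_n$ with $s'u\in Us$.
\end{lemma}

\begin{proof}
Call $u$ good if the conclusion holds for every $s\in\Sigma_n$. Scalars are good. If $u$ and
$v$ are good, choose $s'$ with $s'v\in Us$ and $s''$ with $s''u\in Us'$. Then $s''uv\in Us$,
so $uv$ is good. By Observation~(2), any two elements of $\Sigma_n$ have a common left
multiple in $\Sigma_n$, so $u+v$ is good as well.

It remains to check that a homogeneous $x\in\g$ is good. As $\g_{\geq n}$ is an ideal,
$[s,x]$ is a homogeneous element of $U\g_{\geq n}$. By Observation~(2) there is an
$s''\in\Sigma_n$ with $s''[s,x]\in Us$. Then $(s''s)x=s''xs+s''[s,x]$ lies in $Us$.
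\end{proof}

Inverting all of $\Sigma_n$ is too coarse for our purposes, since it also inverts
$\Sigma_m$ for every $m>n$. To keep different ranges of degrees apart we use algebraic
microlocalization, as in~\cite{AVV}. We include the construction, which does not need $U$
to be Ore. Let $h$ be a central variable of degree zero.

\begin{lemma}\label{micro}
To each nonzero homogeneous $f\in S$ one can associate a ring $E_f$ and a homomorphism
$U\to E_f$ such that the following hold:
\begin{enumerate}
\item[(i)] $E_1=U\otimes\K((h))$;
\item[(ii)] if $f$ divides $f'$ there is a homomorphism $E_f\to E_{f'}$ under $U$, and these
homomorphisms are compatible with composition;
\item[(iii)] if $u\in U$ is nonzero and homogeneous and $\sigma(u)$ divides $f$, then $u$ is
invertible in $E_f$;
\item[(iv)] suppose that $f_1,\ldots,f_r$ involve pairwise disjoint sets of variables, and
for $I\subset\{1,\ldots,r\}$ put $f_I=\prod_{j\in I}f_j$. Then the complex
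\[ C^q=\bigoplus_{|I|=q}E_{f_I},\qquad 0\leq q\leq r, \]
whose differential is the alternating sum of the maps in {\rm (ii)}, has $H^q(C)=0$ for
$q<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\bigoplus_{i\geq 0}(F_iU)h^i\subset U[h]$ be the Rees ring. It has no $h$-torsion,
$B/hB=S$, and $B[h^{-1}]=U[h,h^{-1}]$. Choose a homogeneous lift $\tilde f\in B$ of $f$.
As $S$ is commutative, $\ad(\tilde f)$ sends $B$ into $hB$. So in $B/h^mB$, for $N\geq m$,
\[ \tilde f^{\,N}y=\sum_{i<m}\binom{N}{i}\ad(\tilde f)^i(y)\,\tilde f^{\,N-i}. \]
Therefore the powers of $\tilde f$ form a left Ore set in $B/h^mB$. They are not zero
divisors, because $S$ is a domain. Let $A_{f,m}$ be the localization. Localization is exact,
so multiplication by $h^i$ identifies $S[f^{-1}]$ with $h^iA_{f,m}/h^{i+1}A_{f,m}$ for $i<m$.

An element of $A_{f,m}$ is invertible if and only if it is invertible modulo $h$. So by the
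universal property of localization, $A_{f,m}$ is independent of the lift $\tilde f$, and
there are compatible maps $A_{f,m}\to A_{f',m}$ when $f$ divides $f'$. Let $A_f$ be the
inverse limit over $m$, formed in each degree separately. Then $A_f$ has no $h$-torsion, is
$h$-adically complete in each degree, and satisfies $A_f/hA_f=S[f^{-1}]$. Put
$E_f=A_f[h^{-1}]$. It receives a map from $U\subset B[h^{-1}]$, and (ii) holds.

In each degree, $B$ is a free $\K[h]$-module of finite rank, and this gives~(i). For~(iii),
let $u$ have word length $l$. Then $h^lu$ is a homogeneous element of $B$ whose reduction
$\sigma(u)$ is invertible in $S[f^{-1}]$. By completeness, $h^lu$ is invertible in $A_f$.

For (iv), consider the corresponding complex with terms $\bigoplus A_{f_I}$. Let $S_j$ be
the polynomial ring on the variables occurring in $f_j$. Modulo $h$, our complex is the
tensor product over $\K$ of the two-term complexes $S_j\to S_j[f_j^{-1}]$ and the polynomial
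ring on the remaining variables. Each map $S_j\to S_j[f_j^{-1}]$ is injective, so this tensor
product is exact in cohomological degrees $q<r$. Hence a homogeneous $q$-cocycle $z$ with
$q<r$ can be written as $z=dy_0+hz_1$, and $z_1$ is a cocycle since there is no $h$-torsion.
Iterating gives $z=d(\sum_i h^iy_i)$. Inverting $h$ proves~(iv).
\end{proof}

Now let $M$ be a left $U$-module, and fix a free resolution $P$ of $M$ with a homogeneous
basis. Call a subcomplex of $P$ \emph{finite} if it is spanned by finitely many basis
elements. Then $P$ is the directed union of its finite subcomplexes.

\begin{lemma}\label{null}
Suppose that $U$ is Ore and $M$ is deeply torsion. Let $F\subset P$ be a finite subcomplex
and let $n\geq 1$. Then there are a finite subcomplex $F'\supset F$ and a nonzero homogeneous
$f\in S$, involving only variables of degree at least $n$, such that the inclusion
$E_f\otimes_UF\to E_f\otimes_UF'$ is null homotopic.
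\end{lemma}

\begin{proof}
By Lemma~\ref{ore} we may form the ring of fractions $Q=\Sigma_n^{-1}U$. It is flat as a
right $U$-module, and $Q\otimes_UM=0$ because $M$ is deeply torsion. So $Q\otimes_UP$ is an
exact, bounded below complex of free modules, and is therefore contractible. A contraction
carries $Q\otimes_UF$ into $Q\otimes_UF'$ for some finite $F'\supset F$. This gives a null
homotopy of the inclusion $Q\otimes_UF\to Q\otimes_UF'$.

For a finite set $\Theta\subset\Sigma_n$, let $U[\Theta^{-1}]$ be the ring obtained from $U$
by freely adjoining inverses of the elements of $\Theta$. Then $Q$ is the filtered colimit of
the rings $U[\Theta^{-1}]$, since both have the same universal property. The null homotopy
consists of finitely many elements of $Q$ satisfying finitely many equations, so it is
defined over $U[\Theta^{-1}]$ for some $\Theta$. Put $f=\prod_{s\in\Theta}\sigma(s)$. By
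Observation~(1) it involves only variables of degree at least $n$. By
Lemma~\ref{micro}\,(iii), the map $U\to E_f$ factors through $U[\Theta^{-1}]$, and the lemma
follows.
\end{proof}

\begin{theorem}\label{vanish}
If $U$ is Ore and $M$ is deeply torsion, then $\Tor_i^U(U^\vee,M)=0$ for all~$i$.
\end{theorem}

\begin{proof}
For a finite subcomplex $F$ and a bounded cochain complex $G$ of left $U$-modules, write
$H^*(F;G)$ for the cohomology of the total complex $\Hom_U(F,G)$. Fix $i$ and a finite
subcomplex $F^0$. We will find a larger finite subcomplex $F'$ for which the restriction
$H^i(F';U)\to H^i(F^0;U)$ is zero. By Observation~(3), the map
$H_i(U^\vee\otimes_UF^0)\to H_i(U^\vee\otimes_UF')$ is then zero. As $\Tor_i^U(U^\vee,M)$ is
the colimit of the groups $H_i(U^\vee\otimes_UF)$, this will prove the theorem.

Let $r=i+1$. Apply Lemma~\ref{null} $r$ times, each time taking $n$ larger than the degrees
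of all the variables used so far. We obtain finite subcomplexes
\[ F^0\subset F^1\subset\cdots\subset F^r \]
and polynomials $f_1,\ldots,f_r$ in pairwise disjoint sets of variables, such that the
inclusion $F^{j-1}\to F^j$ is null homotopic over $E_{f_j}$. Let $C$ be the complex of
Lemma~\ref{micro}\,(iv). Let $G_j\subset C$ be the subcomplex formed by the summands
$E_{f_I}$ for which $I$ meets $\{1,\ldots,j\}$. Thus $G_0=0$ and $C/G_r=E_1$.

We claim that the restriction $H^*(F^j;G_j)\to H^*(F^0;G_j)$ is zero for $0\leq j\leq r$.
This is clear for $j=0$. For $j>0$, the quotient $G_j/G_{j-1}$ is the sum of the $E_{f_I}$
with $\min I=j$, so it is a complex of left $E_{f_j}$-modules. Hence the restriction
\[ H^*(F^j;G_j/G_{j-1})\longrightarrow H^*(F^{j-1};G_j/G_{j-1}) \]
is zero. So any class in $H^*(F^j;G_j)$, when restricted to $F^{j-1}$, comes from
$H^*(F^{j-1};G_{j-1})$. By induction its further restriction to $F^0$ is zero. This proves
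the claim.

The complex $C$ has no cohomology below degree $r$, and any finite subcomplex $F$ is free and
lies in non-negative homological degrees. So $H^i(F;C)=0$, and the connecting map
\[ H^i(F;E_1)\longrightarrow H^{i+1}(F;G_r) \]
is injective. It is natural in $F$, so the claim implies that
$H^i(F^r;E_1)\to H^i(F^0;E_1)$ is zero. Finally, $H^i(F;E_1)=H^i(F;U)\otimes\K((h))$ by
Lemma~\ref{micro}\,(i). We may therefore take $F'=F^r$.
\end{proof}

\section{Lie algebras of finite depth}\label{sec:depth}

In this section we prove Theorem~\ref{lie}. For a graded Lie algebra $L$ and a right
$UL$-module $N$, write $H_*(L;N)=\Tor^{UL}_*(N,\K)$, and put
\[ D_i(L)=H_i(L;UL^\vee). \]
The graded dual of $D_i(L)$ is $\Ext^i_{UL}(\K,UL)$, so $L$ has finite depth exactly when
$D_*(L)\neq 0$. Let $E\subset L$ be a subalgebra. By the PBW Theorem, $UL$ is a free left
$UE$-module with finitely many generators in each degree. Therefore
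\begin{equation}\label{res}
\text{$UL^\vee$ is a direct sum of shifted copies of $UE^\vee$ as a right $UE$-module.}
\end{equation}

The first lemma belongs to the theory of depth developed by F\'elix, Halperin, Thomas and
their collaborators; compare~\cite{FHJLT,FHT4}. We give a proof for completeness.

\begin{lemma}\label{depth}
Suppose that $D_i(L)\neq 0$. Then the following hold:
\begin{enumerate}
\item[(i)] there is a finitely generated subalgebra $E_0$ such that $D_i(E)\neq 0$ for every
subalgebra $E\supset E_0$;
\item[(ii)] every ideal of $L$ has finite depth;
\item[(iii)] some finitely generated subalgebra has finite dimensional centralizer in~$L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Homology commutes with directed unions, so a nonzero class $\alpha\in D_i(L)$ comes from
$H_i(E_0;UL^\vee)$ for some finitely generated $E_0$. It then comes from $H_i(E;UL^\vee)$ for
every $E\supset E_0$, and~(\ref{res}) gives~(i). If $I$ is an ideal with $D_*(I)=0$, then
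$H_*(I;UL^\vee)=0$ by~(\ref{res}), and the Hochschild--Serre spectral sequence gives
$D_*(L)=0$. This proves~(ii).

For (iii) we use the following statement, which holds in any graded Lie algebra $L$.
\begin{quote}
$(*)$ If $E$ and $Z$ are commuting subalgebras, $E\cap Z=0$, and $Z$ is infinite dimensional,
then $H_*(E;UL^\vee)\to D_*(L)$ is zero.
\end{quote}
To prove it, note first that $D_0(Z)=0$. Indeed, its dual consists of the $u\in UZ$ with
$Zu=0$. But if $u\neq 0$ and $x\in Z$ is a nonzero element of larger degree, then $xu\neq 0$
by the PBW Theorem. Now the map in $(*)$ factors through $H_*(E\times Z;UL^\vee)$.
By~(\ref{res}) and the K\"unneth formula, the map into this group is a sum of copies of
\[ D_*(E)\otimes UZ^\vee\longrightarrow D_*(E)\otimes D_0(Z)\subset D_*(E)\otimes D_*(Z), \]
which is zero.

In an infinite dimensional abelian Lie algebra, every finite dimensional subalgebra has an
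infinite dimensional complement. So by $(*)$ such a Lie algebra has infinite depth. By (i)
and (ii), the centre of $E_0$ has finite depth, and it is therefore finite dimensional. Let
$Z$ be the centralizer of $E_0$ in $L$. As $Z\cap E_0$ is the centre of $E_0$, we have
$Z_{\geq n}\cap E_0=0$ for large $n$. Since $\alpha\neq 0$, statement $(*)$ implies that
$Z_{\geq n}$ is finite dimensional. Hence so is~$Z$.
\end{proof}

Write $V(t)=\sum_j(\dim V_j)t^j$ for the Hilbert series of $V$. For real $t>0$ we regard it
as an element of $[0,\infty]$.

\begin{lemma}\label{odd}
If $L$ has finite depth, then there are a polynomial $\pi(t)$ and integers $e_1,\ldots,e_l$
such that
\[ L_\odd(t)\leq\pi(t)+(t^{-e_1}+\cdots+t^{-e_l})\,L_\ev(t)\qquad\text{for all $t>0$.} \]
Moreover, if $L$ is infinite dimensional then so is $L_\ev$.
\end{lemma}

\begin{proof}
The ideal $I=L_\odd+[L_\odd,L_\odd]$ has finite depth by Lemma~\ref{depth}\,(ii). Every finite
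subset of $I$ lies in a subalgebra generated by finitely many odd elements. So by
Lemma~\ref{depth}\,(iii), there are odd elements $x_1,\ldots,x_l$ whose common centralizer in
$I$ is finite dimensional. Thus the map
\[ L_\odd\longrightarrow (L_\ev)^{l},\qquad w\longmapsto([x_1,w],\ldots,[x_l,w]) \]
has finite dimensional kernel. Both assertions follow, with $e_j$ the degree of $x_j$.
\end{proof}

Let $sL$ be the suspension of $L$, and let $\Gamma^j$ be the $j$-th divided power of
$sL_\odd$. It is a left $U(L_\ev)$-module under the adjoint action, and
$\Gamma^j(t)\leq(tL_\odd(t))^j$. The next lemma shows that these modules are too small to
contain anything free. The first half of its proof is an argument of Anick~\cite{An}.

\begin{lemma}\label{torsion}
Let $L$ be finitely generated, infinite dimensional and of finite depth. Then each $\Gamma^j$
is a deeply torsion $U(L_\ev)$-module.
\end{lemma}

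\begin{proof}
Put $\g=L_\ev$ and $A=UL$, and let $\rho$ be the radius of convergence of $\g(t)$. We have
$\rho>0$ because $L$ is finitely generated, and $\rho\leq 1$ because $\g$ is infinite
dimensional by Lemma~\ref{odd}.

We claim that $\g(\rho)=\infty$. This is clear if $\rho=1$. Suppose that $\rho<1$ and
$\g(\rho)<\infty$. Then $L(\rho)<\infty$ by Lemma~\ref{odd}, so the PBW product formula gives
$A(\rho)<\infty$. Let the generators of $L$ have degree at most $e$. For a large enough $m$,
the subspace $V=A_m\oplus\cdots\oplus A_{m+e-1}$ satisfies $V(\rho)<1$. Any monomial in the
generators of degree at least $m$ has an initial segment in $V$. Therefore
$A=\sum_{l\geq 0}V^lA_{<m}$, and
\[ A(t)\leq\frac{A_{<m}(t)}{1-V(t)}\qquad\text{whenever $V(t)<1$.} \]
As $V(t)$ is a polynomial, $A(t)$ is finite for some $t>\rho$. This is impossible since
$\g(t)\leq A(t)$, and the claim is proved. Thus $\g(t)\to\infty$ as $t$ increases to $\rho$.

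Now suppose that a homogeneous $v\in\Gamma^j$ is annihilated by no element of $\Sigma_n$.
Then $u\mapsto uv$ embeds $U\g_{\geq n}$ in $\Gamma^j$, raising degrees by the degree $|v|$
of $v$. The PBW Theorem and the inequality $(1-x)^{-1}\geq\exp(x)$ give
$(U\g_{\geq n})(t)\geq\exp(\g_{\geq n}(t))$ for $0<t<1$. Together with Lemma~\ref{odd} this
yields, for some constant $c$ and all $t\in[\rho/2,\rho)$,
\[ t^{|v|}\exp\bigl(\g(t)-\g_{<n}(t)\bigr)\leq\Gamma^j(t)\leq c\,(1+\g(t))^j. \]
This fails for $t$ close to $\rho$.
\end{proof}

\begin{lemma}\label{filter}
Put $\g=L_\ev$. If $\Tor_q^{U\g}(U\g^\vee,\Gamma^j)=0$ for all $j$ and all $q\leq i$, then
$D_i(L)=0$. In particular, $D_i(L)=0$ if $L$ is finite dimensional and $i<\dim\g$.
\end{lemma}

\begin{proof}
The groups $D_*(L)$ are the homology of the Cartan--Chevalley--Eilenberg complex
\[ UL^\vee\otimes\Lambda(s\g)\otimes\bigoplus_{j\geq 0}\Gamma^j; \]
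see~\cite{Ha}. The terms of the differential coming from the action of $\g$, and from
brackets with an element of $\g$, preserve $j$. The action of $L_\odd$ lowers $j$ by one, and
the bracket of two odd elements lowers it by two. So the complex has an increasing filtration
by $j$. The $j$-th quotient is the complex of $\g$ with coefficients in
$UL^\vee\otimes\Gamma^j$, shifted by $j$. Its homology in degree $i$ is
$\Tor^{U\g}_{i-j}(UL^\vee,\Gamma^j)$, which vanishes by~(\ref{res}) and the hypothesis. Hence
$D_i(L)=0$.

If $L$ is finite dimensional, each $\Gamma^j$ has a finite filtration with trivial quotients.
Also $\Ext^q_{U\g}(\K,U\g)=0$ for $q<\dim\g$, since the word length filtration reduces this to
the corresponding fact about the Koszul complex of a polynomial ring. So the hypothesis holds
for $i<\dim\g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lie}]
Choose $i$ with $D_i(L)\neq 0$. By Lemma~\ref{odd}, $L_\ev$ is infinite dimensional. So by
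Lemma~\ref{depth}\,(i) there is a finitely generated subalgebra $E$ with $D_i(E)\neq 0$ and
$\dim E_\ev>i$. By the last assertion of Lemma~\ref{filter}, $E$ is infinite dimensional.

Let $U=U(E_\ev)$. By Lemma~\ref{torsion}, the divided powers of $sE_\odd$ are deeply torsion
$U$-modules. If $U$ were Ore, then Theorem~\ref{vanish} and Lemma~\ref{filter} would give
$D_i(E)=0$. So there are nonzero homogeneous $a',b'\in U$ with $Ua'\cap Ub'=0$. Neither is a
scalar. Put $a=b'a'$ and $b=a'b'$. These have the same positive degree, and $Ua\cap Ub=0$. As
$U$ is a domain, the map $(u,v)\mapsto ua+vb$ is injective on $U\oplus U$. Since $UL$ is a free
right $U$-module, it is also injective on $UL\oplus UL$.

Let $\phi\colon T(\alpha,\beta)\to UL$ send $\alpha$ to $a$ and $\beta$ to $b$. Suppose that
$\phi$ has a kernel, and take a nonzero homogeneous element $x\alpha+y\beta$ of least degree in
it. Then $\phi(x)a+\phi(y)b=0$, so $\phi(x)=\phi(y)=0$. By minimality $x=y=0$, a contradiction.
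Thus $a$ and $b$ generate a free algebra $T=T(a,b)$.

Finally, the resolution $0\to T\oplus T\to T\to\K\to 0$ identifies $\Tor_1^T(UL,\K)$ with the
kernel of $(u,v)\mapsto ua+vb$, which is zero. A bounded below graded module over a connected
graded algebra is free if its first Tor group with $\K$ vanishes. Hence $UL$ is a free right
$T$-module.
\end{proof}

\section{The case of loop spaces}

To apply Theorem~\ref{lie} we need three known results about a simply-connected $CW$-complex
$X$ of finite type.
\begin{enumerate}
\item[(i)] There is an isomorphism of algebras $H_*(\Omega X;\Q)\cong UL_X$~\cite{MM}.
\item[(ii)] If $X$ is finite and $p>\dim X$ is an odd prime, then $H_*(\Omega X;\mathbb{F}_p)$
is the enveloping algebra of a graded Lie algebra~\cite{Ha}.
\item[(iii)] If $X$ has Lusternik--Schnirelmann category $c<\infty$ and $A=H_*(\Omega X;\K)$,
then $\Ext^i_A(\K,A)\neq 0$ for some $i\leq c$. This is proved in~\cite{FHJLT} for $\K=\Q$ and
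in~\cite{FHLT} for any field.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $X$ is not contractible. Then $\dim X\geq 2$, so any prime $p>\dim X$ is
odd. By (i)--(iii), $H_*(\Omega X;\K)=UL$ for a graded Lie algebra $L$ of finite depth, and
$L=L_X$ if $\K=\Q$. If $L$ is finite dimensional, then $UL$ has polynomial growth by the PBW
Theorem. Otherwise Theorem~\ref{lie} gives alternative~(b). The two alternatives exclude each
other, since $T(a,b)$ grows exponentially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $a,b\in UL_X$ be given by Theorem~\ref{lie}, and let $d$ be their degree. After
multiplication by a nonzero integer they lift to $H_d(\Omega X;\Z)$. The lifts satisfy no
relation, because their rational images satisfy none. This proves~(a). The map
$(u,v)\mapsto ua+vb$ embeds two copies of $H_n(\Omega X;\Q)$ in $H_{n+d}(\Omega X;\Q)$, which
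proves~(b).

For (c), let $I$ be the kernel of $L_X\to L_Y$. It is an infinite dimensional ideal, and it has
finite depth by Lemma~\ref{depth}\,(ii). Apply Theorem~\ref{lie} to $I$. The resulting classes
have positive degree in $UI$, so they are killed by $H_*(\Omega g;\Q)$. As $UL_X$ is a free
right $UI$-module, it is also free over the tensor algebra they generate.
\end{proof}

\begin{example}
An elliptic complex of dimension $n$ has total Betti number at most
$2^n$~\cite[Section~32]{RHT}. So let $M$ be any closed simply-connected $n$-manifold with
$\dim H_*(M;\Q)>2^n$. Then $H_*(\Omega M;\Z)$ contains a free ring on two generators, and
$H_*(\Omega M;\Q)$ is a free module over its rationalization. Nothing is assumed about the
higher connectivity of $M$, its cup products, or the torsion in its homology.
\end{example}

\section{Local rings}

We finish with the application to commutative algebra. Let $R$ be a commutative Noetherian
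local ring with residue field $\K$. The Yoneda algebra $\Ext_R^*(\K,\K)$ is the enveloping
algebra of a graded Lie algebra $\pi^*(R)$, called the homotopy Lie algebra of $R$. By a
theorem of Gulliksen, $\pi^*(R)$ is finite dimensional only if $R$ is a complete intersection.
Both facts can be found in~\cite[Sections~7 and~10]{Av2}.

\begin{proof}[Proof of Theorem~\ref{local}]
By~\cite{FHJLT}, $\pi^*(R)$ has finite depth. As $R$ is not a complete intersection,
$\pi^*(R)$ is infinite dimensional. The result now follows from Theorem~\ref{lie}.
\end{proof}

\end{document}
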